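\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Area}{Area}

\title{Equidistribution on surfaces without ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a generic metric with conjugate points on a closed oriented surface of any genus, we show that some sequence of Laplace eigenfunctions equidistributes in phase space. The geodesic flow is not assumed to be ergodic. The main step is a rigidity theorem: for such metrics, the Liouville measure is the only flip-invariant measure which is preserved by the geodesic flow and projects to the area. We prove rigidity for real analytic metrics under explicit hypotheses.
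\end{abstract}

\maketitle

\addtocounter{section}{1}

Two basic facts single out the Liouville measure on a surface with ergodic geodesic flow. It is the semiclassical limit of a sequence of eigenfunctions, by the theorem of Shnirelman, Zelditch and Colin de Verdi\`ere~\cite{Sh,Ze,CdV}. It is also the only invariant probability measure which projects to the normalized area. The second fact was conjectured in negative curvature by Katok--Knieper--Weiss~\cite{KKW} and proved recently by Han~\cite{Han}.

Both statements fail on some flat tori, and both proofs use ergodicity. This paper shows that they survive for generic metrics with conjugate points, the second one for flip-invariant measures. These metrics include open sets on which KAM tori rule out ergodicity.

Our first result (Theorem~\ref{t:rigid}) concerns invariant measures. Besides Han's theorem, the closest earlier result is that of Flaminio~\cite{Fl} for positively curved spheres; see also Bohr--Lefeuvre--Paternain~\cite{BLP}. On the sphere there are no holomorphic differentials of positive degree, which settles the question. In genus at least two they exist in abundance, and we use conjugate points and horseshoes in place of ergodicity.

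The second result (Theorem~\ref{t:generic}) produces equidistributed eigenfunctions. Known equidistribution theorems for non-ergodic systems treat an ergodic part of phase space, as in Rivi\`ere~\cite{Ri}, or the position variable in special geometries, as in Marklof--Rudnick~\cite{MR}.

\smallsection{Motivation}
By the local Weyl law, eigenfunctions always equidistribute on average. If the flow has several invariant regions of positive volume, one expects most individual eigenfunctions to live in only one of them. It is then unclear whether even one sequence converges to the Liouville measure. We show that generically such a sequence exists. We do not claim that it has positive density.

\smallsection{Setup}
Let $M$ be a closed connected oriented surface and $\mathcal G$ the space of smooth metrics on it, with the $C^\infty$ topology. For $g\in\mathcal G$, let $\pi:SM\to M$ be the unit tangent bundle, which we identify with $S^*M$. Denote by $\varphi_t$ the geodesic flow and by $\mu_g$ the Liouville probability measure. The \emph{Liouville entropy} is the entropy of $\varphi_1$ with respect to $\mu_g$.

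We call $g$ \emph{rigid} if $\mu_g$ is the only probability measure $\mu$ on $SM$ such that
\begin{equation}\label{e:class}
(\varphi_t)_*\mu=\mu,\qquad \mu\text{ is invariant under }v\mapsto -v,\qquad \pi_*\mu=\frac{dA_g}{\Area(M,g)}.
\end{equation}

Fix a semiclassical quantization $\Op_h$, see~\cite{Zw}. Let $u_j$ be real and $L^2$ normalized, with $-h_j^2\Delta_gu_j=u_j$ and $h_j\to0$. We say that $u_j$ \emph{equidistributes in phase space} if
$$
\langle\Op_{h_j}(a)u_j,u_j\rangle\to\int a\,d\mu_g\quad\text{for all }a\in C_0^\infty(T^*M).
$$
We say that it \emph{equidistributes in $M$} if $u_j^2\,dA_g$ converges weakly to the normalized area.

In genus at least two we use the following generic condition:
\begin{enumerate}
\item[(U)] in each nontrivial free homotopy class, all shortest closed geodesics have the same image.
\end{enumerate}

\smallsection{Results}
We begin with sufficient conditions for rigidity.

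\begin{theo}\label{t:rigid}
The metric $g$ is rigid in each of the following cases:
\begin{enumerate}
\item $M$ has genus at least two, and $g$ is real analytic, has conjugate points, and satisfies {\rm(U)};
\item $M$ is a torus, and $g$ is real analytic with positive topological entropy;
\item the Liouville entropy of $g$ is positive, or $M$ is a sphere.
\end{enumerate}
\end{theo}

Case (3) is a short addition to the method of~\cite{Han}; the substance is in cases (1) and (2). For generic smooth metrics we obtain

\begin{theo}\label{t:generic}
There is a residual set $\mathcal R\subset\mathcal G$ with the following property. If $g\in\mathcal R$ has conjugate points or positive Liouville entropy, then
\begin{enumerate}
\item some sequence of eigenfunctions of $\Delta_g$ equidistributes in phase space;
\item $g$ is rigid. In particular, every sequence of real eigenfunctions which equidistributes in $M$ also equidistributes in phase space.
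\end{enumerate}
\end{theo}

\noindent\textbf{Remarks}.
(i) Having conjugate points is an open condition. It holds for all metrics on the sphere and, by Hopf's theorem, for all non-flat metrics on the torus.

(ii) In genus at least two, Theorem~\ref{t:generic} leaves out the metrics which have no conjugate points and zero Liouville entropy. We cannot treat them, and we know no example of one. They must have focal points~\cite{Pe}, and they form a nowhere dense set in the $C^2$ topology~\cite{Ru}. We also do not know whether analyticity or (U) is needed in Theorem~\ref{t:rigid}.

(iii) Section~\ref{s:examples} shows that genericity, flip invariance, and the entropy assumption on the torus cannot be dropped.

\smallsection{Ideas of the proofs}
Following Han, we attach to a measure $\mu\neq\mu_g$ satisfying~\eqref{e:class} a nonconstant bounded first integral $w$ which is holomorphic in the fibers. We must show that no such $w$ exists.

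The analytic wavefront set of $w$ lies in a half-space, and conjugate points rotate every covector out of that half-space. So $w$ is analytic near geodesics with conjugate points. (For the microlocal role of conjugate points in the X-ray transform, see~\cite{MSU}.) It is classical that a transverse homoclinic orbit excludes analytic integrals~\cite{Mos}; see also Kozlov~\cite{Ko}. Our $w$, however, need not even be continuous near the horseshoe. We show in \S\ref{s:stable} that a single point of analyticity on a stable manifold suffices. In \S\ref{s:find} we find such a point, using Morse's theory of minimal geodesics.

Theorem~\ref{t:generic} is proved in \S\ref{s:eigen}. Combining a Weyl law with a Baire argument is the strategy of Marques--Neves--Song~\cite{MNS}, and varying eigenvalues to detect semiclassical measures appears in Hassell~\cite{Has}. The argument of~\cite{MNS} yields averages of several critical points, whereas we need a single eigenfunction. We find it as a critical point of a Hartree-type functional and control its Morse index, in the spirit of Lions~\cite{Li}.

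\section{Preliminaries}

Let $X$ generate $\varphi_t$, let $V$ generate the rotations $R_\theta$ of the fibers, and put $X_\perp=[V,X]$. Then $[V,X_\perp]=-X$ and $[X,X_\perp]=KV$, where $K$ is the curvature. The contact form $\alpha$ satisfies $\alpha(X)=1$ and $\alpha(X_\perp)=\alpha(V)=0$. A vector in $\ker\alpha$ evolves under $d\varphi_t$ as $JX_\perp+\dot JV$, where $\ddot J+KJ=0$.

\subsection{Fiberwise holomorphic first integrals}

Every distribution on $SM$ has a Fourier expansion $u=\sum u_k$ with $Vu_k=iku_k$. We recall from~\cite{GK} that $X=\eta_++\eta_-$, where the vector fields $\eta_\pm=\frac12(X\mp iX_\perp)$ shift $k$ by $\pm1$. Hence $Xu=0$ if and only if
\begin{equation}\label{e:ladder}
\eta_+u_{k-2}+\eta_-u_k=0\quad\text{for all }k.
\end{equation}
On the $k$th mode, $\eta_-$ is a $\bar\partial$ operator. It is elliptic, and its kernel consists of the holomorphic $k$-differentials. Put
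$$
\mathcal H=\{w\in L^\infty(SM):\ Xw=0,\ w_k=0\text{ for }k<0\}.
$$
The next lemma is Han's construction~\cite{Han}, which builds on the algebra structure found in~\cite{BLP}. We include the proof.

\begin{lemm}\label{l:han}
If $\mathcal H$ consists of constants, then $g$ is rigid.
\end{lemm}

\begin{proof}
Let $\mu$ satisfy~\eqref{e:class}, and let $\mu_x$ be its conditional probability measures on the fibers. Its Fourier modes are $f_k(x,\theta)=\int e^{ik(\theta-\theta')}d\mu_x(\theta')$. Thus $f_0=1$, $|f_k|\leq1$, and the odd modes vanish. By~\eqref{e:ladder} and ellipticity, the $f_k$ with $k\geq0$ are smooth, and $\eta_-f_2=0$. Define
$$
F(v,\zeta)=1+2\sum_{k\geq1}\zeta^kf_k(v),\qquad|\zeta|<1.
$$
Then $\operatorname{Re}F\geq0$, since $\operatorname{Re}F$ is the Poisson integral of $\mu_x$. As a formal power series in $\zeta$, $F$ is annihilated by the derivation $\zeta^2\eta_++\eta_-$. Therefore so is
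$$
\frac{F-1}{F+1}=\sum_{k\geq1}\zeta^kw_k.
$$
Here $w_k$ is smooth and $Vw_k=ikw_k$. The series is bounded by $1$, so $w=\sum w_k$ lies in $L^\infty$, and $w\in\mathcal H$ by~\eqref{e:ladder}. If $w$ is constant, then $w=0$. This gives $F=1$ and $\mu=\mu_g$.
\end{proof}

The modes of any $w\in\mathcal H$ are smooth, again by~\eqref{e:ladder}. For every $v\in SM$ define
$$
w^v(\zeta)=\sum_{k\geq0}\zeta^kw_k(v),\qquad|\zeta|<1.
$$
For almost every $v$, this is a bounded holomorphic function with boundary values $w(R_\theta v)$. By continuity of the modes, $|w^v|\leq\|w\|_\infty$ for all $v$, and the boundary function of $w^v$ is weak-$*$ continuous in $v$. Consequently, if $w$ is continuous on an open set $U$, then for \emph{every} $v$
\begin{equation}\label{e:trace}
w^v(e^{i\theta})=w(R_\theta v)\quad\text{for almost all }\theta\text{ with }R_\theta v\in U.
\end{equation}
We repeatedly use the Riesz uniqueness theorem: a bounded holomorphic function on a disc or half-plane is constant if its boundary values are constant on a set of positive measure.

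\begin{lemm}\label{l:unique}
If $w\in\mathcal H$ equals a constant $c$ on a set of positive measure, then $w\equiv c$.
\end{lemm}

\begin{proof}
By the theorems of Fubini and Riesz, all modes of $w-c$ vanish over a subset of $M$ of positive area. By~\eqref{e:ladder}, the lowest nonzero mode would be a holomorphic differential. Such a differential cannot vanish on a set of positive area.
\end{proof}

This already gives case (3) of Theorem~\ref{t:rigid}. If the Liouville entropy is positive, then by Pesin theory~\cite{BP} the measure $\mu_g$ has an ergodic component of positive measure. Each $w\in\mathcal H$ is constant on it, hence constant. On the sphere, the lowest nonzero mode of $w-w_0$ would be a holomorphic differential of positive degree, and there are none. (The mode $w_0$ is holomorphic, hence constant.)

\subsection{Hyperbolic closed geodesics}

Let $\Omega\subset SM$ be the set of vectors whose complete geodesic contains a pair of conjugate points. It is open and invariant. By Sturm's theorem, along a geodesic in $\Omega$ every nonzero solution of $\ddot J+KJ=0$ takes both signs.

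For a hyperbolic closed orbit $\gamma$, we write $W^s(\gamma)$ and $W^u(\gamma)$ for its two-dimensional stable and unstable manifolds.

\begin{lemm}\label{l:horseshoe}
Suppose that the topological entropy is positive. Then there is a hyperbolic closed orbit $\gamma$ with a transverse homoclinic point, and a point $v_0\in\gamma$, such that both branches of the strong stable curve of $v_0$ have infinite length.
\end{lemm}

\begin{proof}
By Katok's theorem~\cite{Ka} (see~\cite{LY} for flows), an iterate of some Poincar\'e map has a horseshoe. Passing to a further iterate, we may assume that it has at least three strips. Let $\gamma$ be the orbit of the fixed point in a strip which is not outermost, and let $\ell$ be its period. The local stable curve of this fixed point meets its unstable curve transversely in every strip. So each branch of the strong stable curve of $v_0\in\gamma$ contains a transverse homoclinic point $q$.

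Suppose that a branch has finite length. Then it has an endpoint $z$, and the iterates of $\varphi_{-2\ell}$ converge to $z$ uniformly on compact arcs of the branch. Applying this to $q$ gives $z\in\gamma$. Then an arc around $q$ converges uniformly to $\gamma$ in backward time, so it lies in $W^u(\gamma)$. This contradicts transversality.
\end{proof}

In genus at least two the topological entropy is always positive~\cite{Di}.

\subsection{Minimal geodesics}\label{s:morse}

Assume that $M$ has genus at least two. Let $\widetilde M$ be its universal cover, $\Gamma$ the deck group, and $\partial\widetilde M$ the circle at infinity. The group $\Gamma$ acts minimally on $\partial\widetilde M$. The stabilizer of a point is trivial or infinite cyclic, and no element exchanges two points fixed by a nontrivial element.

A geodesic in $\widetilde M$ is \emph{minimal} if it minimizes distance between any two of its points. We use the following results of Morse~\cite{Mo}; see also~\cite[Theorem~1.2]{Sc} for (M3).
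\begin{enumerate}
\item[(M1)] A minimal ray has an endpoint in $\partial\widetilde M$, which depends continuously on its initial vector. The two endpoints of a complete minimal geodesic are distinct.
\item[(M2)] If $x_n\to\xi'\in\partial\widetilde M$ and $\xi\neq\xi'$, then the minimal rays from $x_n$ to $\xi$ all meet a fixed compact set.
\item[(M3)] Suppose that the stabilizer of $\xi$ is generated by $\tau\neq1$. Then for each minimal ray $c$ ending at $\xi$ there is a $\tau$-invariant minimal geodesic $c_0$ with $d(c(t),c_0(\mathbb R))\to0$ as $t\to\infty$. Every such $c_0$ projects to a shortest closed geodesic in the class of $\tau$.
\end{enumerate}

\section{Conjugate points on a stable manifold}\label{s:stable}

In this section $g$ is real analytic and $w\in\mathcal H$. We prove

\begin{prop}\label{p:main}
Let $\gamma$ be a hyperbolic closed orbit with a transverse homoclinic point. If $W^s(\gamma)\cap\Omega\neq\emptyset$, then $w$ is constant.
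\end{prop}

\begin{lemm}\label{l:analytic}
The function $w$ is real analytic on $\Omega$.
\end{lemm}

\begin{proof}
We use the analytic wavefront set $\WF_A$, see~\cite[Chapters~8, 9]{Ho}. Since $Xw=0$, the set $\WF_A(w)$ is contained in $\{\xi(X)=0\}$ and is invariant under the lift of $\varphi_t$ to $T^*(SM)$. We claim that
\begin{equation}\label{e:half}
\WF_A(w)\subset\{\xi(V)\geq0\}.
\end{equation}
Take analytic coordinates $(x,\theta)$ with $V=\partial_\theta$, and regard $w$ as periodic in $\theta\in\mathbb R$. For $\xi_\theta<0$, expanding $w$ in modes gives
$$
\Big|\int_{\mathbb R}e^{-\frac ih\theta\xi_\theta-\frac1{2h}(\theta-\theta_0)^2}w(x,\theta)\,d\theta\Big|
\leq C\sqrt h\sum_{k\geq0}e^{-\frac1{2h}(hk-\xi_\theta)^2}\leq Ce^{-\frac1{2h}\xi_\theta^2},
$$
uniformly in $x$. So the FBI transform of $w$ is exponentially small near each covector with $\xi_\theta<0$. This proves~\eqref{e:half}.

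Now let $\xi\in\WF_A(w)$ lie over $v\in\Omega$, and let $\xi_t$ be its orbit. For any vector field $Z$ we have $\frac d{dt}\xi_t(Z)=\xi_t([X,Z])$. Thus $J(t)=\xi_t(V)$ satisfies $\dot J=-\xi_t(X_\perp)$ and $\ddot J+KJ=0$. It is not identically zero, because $\xi\neq0$ and $\xi(X)=0$. So $J$ takes a negative value, contradicting~\eqref{e:half}.
\end{proof}

From now on we use the analytic representative of $w$ on $\Omega$. It is invariant at every point of $\Omega$.

\begin{lemm}\label{l:leaf}
At each point of $W^s(\gamma)\cap\Omega$, the differential $dw$ vanishes on $TW^s(\gamma)$.
\end{lemm}

\begin{proof}
Let $u$ be the real or imaginary part of $w$. Since $Xu=0$, the conditions $\alpha(Y)=0$ and $\iota_Yd\alpha=-du$ define a vector field $Y$ on $\Omega$. It is preserved by $\varphi_t$, so its local flow $\psi_s$ commutes with $\varphi_t$.

Suppose that $du|_{T_pW^s(\gamma)}\neq0$. Moving $p$ slightly in $W^s(\gamma)$, we may assume that $p\notin\gamma$. The form $d\alpha$ vanishes on any plane containing $X$, so $Y(p)\notin T_pW^s(\gamma)$. Let $D\subset W^s(\gamma)\setminus\gamma$ be a small disc around $p$. The points $\psi_s(q)$ with $q\in D$ and $|s|$ small then fill an open subset of $\Omega$.

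By Poincar\'e recurrence, one of these points $z=\psi_s(q)$ satisfies $\varphi_{t_n}z\to z$ for some $t_n\to+\infty$. The map $\psi_{-s}$ is defined and continuous near $z$. Hence
$$
\varphi_{t_n}q=\psi_{-s}(\varphi_{t_n}z)\to q.
$$
This is impossible, since $\varphi_tq$ converges to $\gamma$ and $q\notin\gamma$.
\end{proof}

The set $W^s(\gamma)\cap\Omega$ may have many components, separated by points where we know nothing about $w$. To compare the values of $w$ on them, we rescale one fiber.

Choose $v_1\in\gamma$ at which $V$ is not tangent to $W^u(\gamma)$. This is possible because the zeros of a nonzero Jacobi field are isolated. Let $\Sigma$ be an analytic transversal at $v_1$ which contains the arc $R_\theta v_1$, $|\theta|\ll1$. Let $T$ be the second return map of $\Sigma$. By Hartman's theorem for planar maps~\cite{Har}, there are $C^1$ coordinates $(a,b)$ on $\Sigma$, centered at $v_1$, in which
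$$
T(a,b)=(\lambda a,\lambda^{-1}b),\qquad\lambda>1.
$$
By the choice of $v_1$, the point $R_\theta v_1$ has coordinates $(O(\theta),\beta\theta+o(\theta))$ with $\beta\neq0$.

\begin{lemm}\label{l:same}
The function $w$ takes only one value on $W^s(\gamma)\cap\Omega$.
\end{lemm}

\begin{proof}
Let $c_1,c_2$ be two of its values. By invariance and Lemma~\ref{l:leaf}, there are open intervals $I_1,I_2$ close to $0$ such that $\{0\}\times I_i\subset\Omega$ and $w=c_i$ on $\{0\}\times I_i$. For $\beta s\in I_i$ we have, locally uniformly in $s$,
$$
T^{-n}\big(R_{\lambda^{-n}s}v_1\big)=\big(O(\lambda^{-2n}),\ \beta s+o(1)\big)\to(0,\beta s).
$$
So $R_{\lambda^{-n}s}v_1\in\Omega$ for large $n$, and $w(R_{\lambda^{-n}s}v_1)\to c_i$.

The functions $G_n(z)=w^{v_1}(\exp(i\lambda^{-n}z))$ are holomorphic and uniformly bounded in the upper half-plane. Along a subsequence, their boundary values converge weak-$*$ to those of a bounded holomorphic function $G$. By~\eqref{e:trace}, $G=c_i$ on the interval $\beta^{-1}I_i$ for $i=1,2$. The Riesz theorem gives $c_1=c_2$.
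\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:main}]
Let $c$ be the value in Lemma~\ref{l:same}, and pick $p=(0,b_0)\in\Omega$. Moving the homoclinic point onto the unstable axis, we see that $W^s(\gamma)$ contains a $C^1$ graph $a=\phi(b)$, $|b|<\varepsilon$, with $\phi(0)\neq0$. It therefore contains the graphs
$$
a=\lambda^{-n}\phi(\lambda^{-n}b)
$$
for $b$ near $b_0$ and $n$ large. These converge to the axis $\{a=0\}$ and are disjoint from it. Near $p$ they lie in $\Omega$, so $w=c$ on them.

In analytic coordinates on $\Sigma$ near $p$, take a family of short parallel segments transverse to the axis. On each segment, the zeros of the analytic function $w-c$ accumulate at the axis. So $w=c$ on all these segments, and by invariance on an open subset of $SM$. Lemma~\ref{l:unique} finishes the proof.
\end{proof}

\section{Stable manifolds without conjugate points}\label{s:find}

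We now complete the proof of Theorem~\ref{t:rigid}. Let $\gamma$ and $v_0$ be given by Lemma~\ref{l:horseshoe}. By Lemma~\ref{l:han} and Proposition~\ref{p:main}, it is enough to show that $W^s(\gamma)$ meets $\Omega$. We assume that
\begin{equation}\label{e:noconj}
W^s(\gamma)\cap\Omega=\emptyset
\end{equation}
and derive a contradiction in cases (1) and (2).

\subsection{A smooth Busemann function}

\begin{lemm}\label{l:busemann}
Under~\eqref{e:noconj}, there is a smooth function $b$ on $\widetilde M$ with $|\nabla b|=1$ and bounded Hessian, and a lift $\tilde\gamma$ of $\gamma$, such that every gradient line of $b$ is forward asymptotic to $\tilde\gamma$. Moreover, $\tilde\gamma$ is a gradient line and
\begin{equation}\label{e:busemann}
b(x)=\lim_{t\to+\infty}\big(t-d(x,\tilde\gamma(t))\big).
\end{equation}
\end{lemm}

\begin{proof}
Let $\sigma:\mathbb R\to SM$ parametrize the strong stable curve of $v_0=\sigma(0)$ by arclength in the Sasaki metric. Put $\Psi(t,s)=\pi(\varphi_t\sigma(s))$. Since $\sigma'\in\ker\alpha$,
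$$
\Psi^*g=dt^2+J(t,s)^2ds^2.
$$
Here $J(\cdot,s)$ solves the Jacobi equation, $J^2+\dot J^2=1$ at $t=0$, and $J,\dot J\to0$ as $t\to+\infty$, locally uniformly in $s$.

We use the standard Riccati comparison: if a solution $y$ has no zeros on $[t-1,t+1]$, then $|\dot y(t)|\leq C_0|y(t)|$, with $C_0$ depending only on $\min K$.

We claim that $J$ has no zeros. Otherwise, say $J(t_0)=0$ and $\dot J(t_0)>0$ for some $s$. Let $y$ be the solution with $y(t_0-1)=0$ and $\dot y(t_0-1)=1$. By~\eqref{e:noconj}, $J$ and $y$ are positive for $t>t_0$. Their Wronskian $\dot Jy-J\dot y$ is a positive constant, so $J/y$ increases. Hence $y\to0$, and then $\dot y\to0$ by the Riccati bound. So the Wronskian tends to zero, a contradiction.

It follows that $|\dot J|\leq C_0|J|$, and so $|J(t,s)|\geq C^{-1}e^{-C_0|t|}$. Thus $\Psi^*g$ is a complete metric on $\mathbb R^2$. The local isometry $\Psi$ is then a covering map, which identifies $\mathbb R^2$ with $\widetilde M$.

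Put $b(t,s)=t$ and $\tilde\gamma(t)=(t,0)$. The Hessian of $b$ has eigenvalues $0$ and $\dot J/J$. Since $b$ is $1$-Lipschitz, the lines $s=\mathrm{const}$ are minimal. Finally, $d((t,s),(t,0))\to0$ as $t\to+\infty$, which gives~\eqref{e:busemann}.
\end{proof}

Suppose that $M$ is a torus. Let $\tau$ be the deck transformation which translates $\tilde\gamma$ by its period $\ell$. By~\eqref{e:busemann}, $b\circ\tau=b+\ell$. For any deck transformation $\tau'$, the geodesic $\tau'\tilde\gamma$ is also translated by $\ell$ under $\tau$, since the deck group is abelian. So $b$ grows at unit rate along it, and it is a gradient line. Being $\tau$-invariant and asymptotic to $\tilde\gamma$, it coincides with $\tilde\gamma$. Thus all of $\mathbb Z^2$ preserves $\tilde\gamma$, which is impossible. This proves case (2).

\subsection{Genus at least two}

Let $\mathcal B$ be the closure of $\{b\circ\tau:\tau\in\Gamma\}$ in $C^1_{\mathrm{loc}}(\widetilde M)$ modulo constants. It is compact by the Hessian bound. Each $b'\in\mathcal B$ has a Lipschitz gradient of unit length, so its gradient lines are complete minimal geodesics. By (M1) they have a common forward endpoint $\xi(b')$, and the map
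$$
\xi:\mathcal B\to\partial\widetilde M
$$
is continuous. It is onto because $\Gamma$ acts minimally.

\begin{lemm}\label{l:inj}
Under {\rm(U)}, the map $\xi$ is injective.
\end{lemm}

\begin{proof}
Let $b_1,b_2\in\mathcal B$ have the same endpoint $\xi_0$.

First suppose that the stabilizer of $\xi_0$ is generated by $\tau\neq1$. By (M3) and (U), any two $\tau$-invariant minimal geodesics are lifts of one closed geodesic. So they differ by a deck transformation preserving the pair of fixed points of $\tau$, which must be a power of $\tau$. Hence there is only one such geodesic $c_0$, which we orient towards $\xi_0$. By (M3), all gradient lines of $b_i$ are asymptotic to $c_0$. Therefore
$$
b_i(x)-b_i(y)=\lim_{s\to+\infty}\big(d(y,c_0(s))-d(x,c_0(s))\big),
$$
and $b_1-b_2$ is constant.

Now suppose that the stabilizer is trivial, and that $\nabla b_1\not\equiv\nabla b_2$. By (M1), the two gradients are nowhere opposite. Let $G\subset S\widetilde M$ consist of the unit vectors
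$$
s_1\nabla b_1(x)+s_2\nabla b_2(x),\qquad s_1,s_2>0,\quad\nabla b_1(x)\neq\nabla b_2(x).
$$
This set is open and nonempty. Its boundary lies in the graphs of $\nabla b_1$ and $\nabla b_2$, which are flow invariant and disjoint from $G$. So $G$ is flow invariant. Each vector in $G$ has positive inner product with $\nabla b_1+\nabla b_2$, so
\begin{equation}\label{e:mono}
b_1+b_2\text{ increases strictly along every orbit in }G.
\end{equation}

Any minimal geodesic $c$ with $\dot c\in G$ ends at $\xi_0$. Indeed, otherwise (M2) shows that the gradient line of $b_i$ starting at $c(t)$ passes within a distance $C$ of $c(0)$, for all large $t$. It does so after time at least $t-C$. Hence $b_i(c(t))\leq b_i(c(0))+2C-t$ for $i=1,2$, contradicting~\eqref{e:mono}.

Next, $G\cap\tau G=\emptyset$ for $\tau\neq1$. Otherwise, over some point $x$ the open arcs $G_x$ and $(\tau G)_x$ intersect. The endpoints of the first arc are tangent to minimal geodesics ending at $\xi_0$. Those of the second are tangent to minimal geodesics ending at $\tau\xi_0\neq\xi_0$. So the arcs have no common endpoint, and an endpoint of one lies inside the other. This contradicts the previous paragraph, applied to $G$ or $\tau G$.

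Thus $G$ injects into $SM$ and has finite volume. Poincar\'e recurrence in $G$ now contradicts~\eqref{e:mono}.
\end{proof}

By Lemma~\ref{l:inj}, $\mathcal B$ is homeomorphic to a circle. For each $x$, the map $b'\mapsto\nabla b'(x)$ from $\mathcal B$ to $S_x\widetilde M$ is continuous. It is injective, since $\nabla b'(x)$ determines $\xi(b')$. So it is onto. Every geodesic in $\widetilde M$ is therefore minimal, and $g$ has no conjugate points. This contradiction proves case (1) and completes the proof of Theorem~\ref{t:rigid}.

\section{Equidistributed eigenfunctions}\label{s:eigen}

In this section we prove Theorem~\ref{t:generic}. Let $\mathcal Q\subset\mathcal G$ be the closure of the set of rigid metrics.

\subsection{Density of rigid metrics}

\begin{lemm}\label{l:dense}
The set $\mathcal Q$ contains every metric with conjugate points or positive Liouville entropy.
\end{lemm}

\begin{proof}
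Case (3) of Theorem~\ref{t:rigid} covers positive Liouville entropy and the sphere. Fix an analytic embedding $M\subset\mathbb R^d$; analytic metrics are dense in $\mathcal G$. On the torus, an open dense set of metrics has positive topological entropy~\cite{KW}, so case (2) applies.

In genus at least two, since having conjugate points is open, it suffices to approximate an analytic metric $g$ by analytic metrics satisfying (U). We use a convexity argument in the manner of Ma\~n\'e~\cite{Ma}. Let $E$ be the separable Banach space of real power series $f=\sum c_\beta x^\beta$ with $\sum|c_\beta|R^{|\beta|}<\infty$, where $M\subset\{|x|<R/2\}$. Restriction maps $E$ continuously into $C^\infty(M)$, and its range is dense in $C(M)$.

For a nontrivial free homotopy class, the shortest length in the metric $(1+f)^2g$ is
$$
L(f)=\inf_c\int_c(1+f)\,ds_g.
$$
This is a continuous concave function on the unit ball of $E$. By Mazur's theorem~\cite[Theorem~1.20]{Ph}, it is G\^ateaux differentiable on a residual set. At such an $f$, every minimizer $c$ satisfies $dL(f)f'=\int_cf'\,ds_g$ for all $f'\in E$. So all minimizers define the same measure on $M$ and have the same image. There are countably many classes, so (U) holds for some arbitrarily small $f$.
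\end{proof}

\subsection{A min-max construction}

We start with a statement about matrices.

\begin{lemm}\label{l:matrix}
Let $P_0,A_1,\dots,A_N$ be real symmetric $D\times D$ matrices. Let $\lambda_1(t)\leq\dots\leq\lambda_D(t)$ be the eigenvalues of $P(t)=P_0-\sum t_iA_i$. For $\kappa>0$ and $N<j\leq D$, there exist $t\in\mathbb R^N$, $E\in\mathbb R$ and a real unit vector $u$ such that
\begin{equation}\label{e:crit}
P(t)u=Eu,\qquad\langle A_iu,u\rangle=2\kappa t_i,\qquad\lambda_{j-N}(t)\leq E\leq\lambda_j(0)-\kappa|t|^2.
\end{equation}
\end{lemm}

\begin{proof}
For a unit vector $u$, put $t_i=\langle A_iu,u\rangle/(2\kappa)$. Consider on $\mathbb{RP}^{D-1}$ the function
$$
\Phi(u)=\langle P_0u,u\rangle-\frac1{4\kappa}\sum_i\langle A_iu,u\rangle^2=\langle P(t)u,u\rangle+\kappa|t|^2.
$$
At a critical point we have $P(t)u=Eu$ for some $E$, and the Hessian on $u^\perp$ is
\begin{equation}\label{e:hess}
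y\mapsto2\langle(P(t)-E)y,y\rangle-\frac2\kappa\sum_i\langle A_iu,y\rangle^2.
\end{equation}

We have $\Phi\leq\lambda_j(0)$ on the subspace $\mathbb{RP}^{j-1}$ spanned by the first $j$ eigenvectors of $P_0$. This subspace represents a nonzero class in $H_{j-1}(\mathbb{RP}^{D-1};\mathbb Z_2)$, hence in the homology of any sublevel set containing it. So every Morse function $C^2$-close to $\Phi$ has a critical point of index $j-1$ with value at most $\lambda_j(0)+o(1)$. In the limit we get a critical point $u$ of $\Phi$ with
$$
E+\kappa|t|^2=\Phi(u)\leq\lambda_j(0),
$$
at which~\eqref{e:hess} is nonpositive on a subspace $Y\subset u^\perp$ of dimension $j-1$.

Let $Y'=\{y\in Y:\langle A_iu,y\rangle=0\text{ for all }i\}$. The form of $P(t)-E$ is nonpositive on $Y'\oplus\mathbb Ru$, which has dimension at least $j-N$. Thus $\lambda_{j-N}(t)\leq E$.
\end{proof}

\begin{lemm}\label{l:position}
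For every $g\in\mathcal G$ there are $h_m\to0$, smooth functions $\rho_m\to1$ in $C^\infty(M)$, and real $L^2$ normalized functions $u_m$ such that
\begin{equation}\label{e:eigen}
-h_m^2\Delta_gu_m=\rho_mu_m,\qquad u_m^2\,dA_g\rightharpoonup\frac{dA_g}{\Area(M,g)}.
\end{equation}
\end{lemm}

\begin{proof}
Fix real smooth functions $f=(f_1,\dots,f_N)$ with mean zero. By a diagonal argument, it is enough to obtain the lemma with the last condition replaced by $\int f_iu_m^2\,dA_g\to0$ for $i\leq N$.

Put $\kappa=1+2\sup|f|^2$ and $B=\{t\in\mathbb R^N:|t|\leq\sup|f|/(2\kappa)\}$. Then $|t\cdot f|\leq1/4$ for $t\in B$. For large $j$, let $h^{-2}$ be the $j$th eigenvalue of $-\Delta_g$. Let $\lambda_k(t)$ be the eigenvalues of
$$
P(t)=-h^2\Delta_g-t\cdot f,
$$
so that $\lambda_j(0)=1$.

Apply Lemma~\ref{l:matrix} to the compressions of $P(0)$ and $f_i$ to the span of the first $D$ eigenfunctions of $\Delta_g$. The resulting $t$ lies in $B$. Compression only raises eigenvalues, so the lower bound in~\eqref{e:crit} holds with the eigenvalues of $P(t)$ itself. For fixed $j$, the resulting functions $u$ are bounded in $H^1$ as $D\to\infty$. Taking a limit, we obtain $t\in B$, $E$, and a real normalized $u$ with
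\begin{equation}\label{e:crit2}
P(t)u=Eu,\qquad\int f_iu^2\,dA_g=2\kappa t_i,\qquad\lambda_{j-N}(t)\leq E\leq1-\kappa|t|^2.
\end{equation}

Now let $j\to\infty$. Fix $t'\in B$ and $E'\in(1/4,1)$. The Dirichlet integral is conformally invariant, so the number of $k$ with $\lambda_k(t')\leq E'$ equals the number of eigenvalues at most $h^{-2}$ of the metric $(E'+t'\cdot f)g$. This metric has area $E'\Area(M,g)$. By Weyl's law the number is $(E'+o(1))j$, which is less than $j-N$ for large $j$. Therefore
$$
\liminf_{j\to\infty}\lambda_{j-N}(t')\geq1.
$$
This holds uniformly in $t'\in B$, since the $\lambda_k$ are uniformly Lipschitz. Then~\eqref{e:crit2} gives $E\to1$, $t\to0$, and $\int f_iu^2\,dA_g\to0$. It remains to put $\rho=E+t\cdot f$.
\end{proof}

The function $u_m$ is an eigenfunction of the metric $\rho_mg$, but its eigenvalue may be multiple. To get an open condition we make it simple, without losing the eigenfunction.

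\begin{lemm}\label{l:simple}
Let $-\Delta_gu=\lambda u$, with $\lambda>0$ and $u\neq0$ real. There are $\rho_s\to1$ and $u_s\to u$ in $C^\infty$ as $s\to0$ such that, for small $s\neq0$, $\lambda$ is a simple eigenvalue of $-\Delta_{\rho_sg}$ with eigenfunction $u_s$.
\end{lemm}

\begin{proof}
Take a nonzero $\chi\geq0$ supported in a disc on which $u>0$. Put $u_s=u+s\chi$. Let $\rho_s=-\Delta_gu_s/(\lambda u_s)$ on the disc and $\rho_s=1$ elsewhere. Then $-\Delta_gu_s=\lambda\rho_su_s$, and
$$
\dot\rho:=\partial_s\rho_s|_{s=0}=-\frac{(\Delta_g+\lambda)\chi}{\lambda u}.
$$

Suppose that $\lambda$ is multiple for a sequence of nonzero $s\to0$. Choose normalized real eigenfunctions $v_s$ orthogonal to $u_s$. Along a subsequence they converge to some $v\neq0$, orthogonal to $u$, with $-\Delta_gv=\lambda v$. Green's formula gives $\int(\rho_s-1)v_sv\,dA_g=0$, so $\int\dot\rho\,v^2\,dA_g=0$.

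On the disc we have $(\Delta_g+\lambda)(v^2/u)=2u|\nabla(v/u)|^2$. Integrating by parts,
$$
0=\int\dot\rho\,v^2\,dA_g=-\frac2\lambda\int\chi u\,|\nabla(v/u)|^2\,dA_g.
$$
So $v$ is a multiple of $u$ on an open set, and hence everywhere by unique continuation. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:generic}}

Choose $a_1,a_2,\ldots\in C_0^\infty(T^*M)$ whose span is dense in the supremum norm. Let $\mathcal U_n$ be the set of metrics $g$ for which $-\Delta_g$ has a simple eigenvalue $h^{-2}>n$ whose real normalized eigenfunction satisfies
\begin{equation}\label{e:Un}
\Big|\langle\Op_h(a_k)u,u\rangle_{L^2(dA_g)}-\int a_k\,d\mu_g\Big|<\frac1n\quad\text{for }k\leq n.
\end{equation}
Simple eigenvalues and their eigenfunctions depend continuously on the metric, so $\mathcal U_n$ is open.

We claim that each rigid $g$ lies in $\overline{\mathcal U_n}$. Take $u_m$ from Lemma~\ref{l:position}, and let $\mu$ be the semiclassical measure of a subsequence. Since $\rho_m\to1$ in $C^\infty$, the usual arguments~\cite[Chapter~5]{Zw} apply to the operators $-h_m^2\Delta_g-\rho_m$. They show that $\mu$ is a probability measure on $S^*M$, invariant under the geodesic flow of $g$. It is flip invariant because $u_m$ is real, and it projects to the normalized area by~\eqref{e:eigen}. Rigidity gives $\mu=\mu_g$.

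So for large $m$ in the subsequence,~\eqref{e:Un} holds for the metric $\rho_mg$ and the renormalized function $u_m$. By Lemma~\ref{l:simple}, $\rho_mg\in\overline{\mathcal U_n}$. The claim follows, and with it $\mathcal Q\subset\overline{\mathcal U_n}$.

Next, let $\mathcal V_n$ be the set of $g$ such that every $\mu$ satisfying~\eqref{e:class} obeys
$$
\Big|\int a_k\,d\mu-\int a_k\,d\mu_g\Big|<\frac1n\quad\text{for }k\leq n.
$$
The conditions~\eqref{e:class} pass to weak limits of measures when the metrics converge, so $\mathcal V_n$ is open. It contains all rigid metrics, so $\mathcal Q\subset\overline{\mathcal V_n}$.

The sets $\mathcal U_n\cup(\mathcal G\setminus\mathcal Q)$ and $\mathcal V_n\cup(\mathcal G\setminus\mathcal Q)$ are therefore open and dense. Let $\mathcal R$ be the intersection of all of them. Suppose that $g\in\mathcal R$ has conjugate points or positive Liouville entropy. By Lemma~\ref{l:dense}, $g\in\mathcal Q$, so $g\in\mathcal U_n\cap\mathcal V_n$ for every $n$. Membership in the $\mathcal U_n$ gives part (1), and membership in the $\mathcal V_n$ shows that $g$ is rigid. Finally, if real eigenfunctions equidistribute in $M$, then each of their semiclassical measures satisfies~\eqref{e:class} and so equals $\mu_g$. This completes the proof.

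\section{Examples}\label{s:examples}

We close with three elementary examples which explain the hypotheses.

First, consider the flat torus $\mathbb R^2/(\mathbb Z\times\beta\mathbb Z)$ with $\beta^2$ irrational. Each eigenspace is spanned by at most four exponentials. So every semiclassical measure is carried by at most four directions, and part (1) of Theorem~\ref{t:generic} fails for this metric.

Second, suppose that there is an invariant set $A\subset SM$ of positive measure which is disjoint from $-A$. A KAM island around a generic elliptic closed geodesic is such a set. Then $(1+\mathbf 1_A-\mathbf 1_{-A})\mu_g$ is an invariant probability measure which projects to the normalized area. So flip invariance is needed in~\eqref{e:class}.

Third, let $g=dx^2+f(x)^2dy^2$ be a torus of revolution, with $f>0$ analytic and nonconstant. It has conjugate points and zero topological entropy. Let $\theta$ be the angle with $\partial_x$, so that $I=f(x)\sin\theta$ is the Clairaut integral. For $0<a<\min f$, put
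$$
\mu=\frac{|I|}{\sqrt{I^2-a^2}}\,\mathbf 1_{\{|I|>a\}}\,\mu_g.
$$
This measure is invariant under the flow and the flip. Put $r=\sqrt{f^2-a^2}$. The substitution $p=f\cos\theta$ gives
$$
\int_{\{|I|>a\}}\frac{|I|\,d\theta}{\sqrt{I^2-a^2}}=2\int_{-r}^{r}\frac{dp}{\sqrt{r^2-p^2}}=2\pi
$$
for every $x$. Thus $\mu$ satisfies~\eqref{e:class} and $g$ is not rigid. On the torus, conjugate points cannot replace the entropy assumption in Theorem~\ref{t:rigid}.

\end{document}
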